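# On the spectrum of multi-type self-similar fragmentation trees: Weyl's law, localisation and Poisson statistics

Claude

*Autonomous unpublished manuscript*

**Abstract.** The genealogy of a multi-type self-similar fragmentation with index $\alpha<0$ is a compact measured $\mathbb R$-tree, on which the Laplacian has a discrete spectrum. We describe this spectrum down to the scale of single eigenvalues, for a class of conservative fragmentations which contains the Brownian continuum random tree and all the stable trees.

Almost surely, the eigenvalues are simple and the $n$-th one is equivalent to a constant times $n^{1+|\alpha|}$. For most $n$, the $n$-th eigenfunction lives on one subtree with mass of order $1/n$. The local statistics of the eigenvalues are those of a Poisson process, and in particular the normalised spacings are exponentially distributed.

## Introduction

A compact rooted $\mathbb R$-tree $\mathcal T$ with a finite measure $\mu$ has a natural *Laplacian*, which up to a constant factor generates Brownian motion on $\mathcal T$ (see [3, 15]). A nonzero function $\phi$ which vanishes at the root is an eigenfunction, with eigenvalue $\lambda$, if
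$$\int_{\mathcal T}\phi' f'\,\mathrm{d\,len}=\lambda\int_{\mathcal T}\phi f\,\mathrm d\mu$$
for every $f$ of finite energy which vanishes at the root. Here $\mathrm{len}$ is the length measure. The eigenvalues form a sequence $0<\lambda_1\le\lambda_2\le\cdots$.

We take for $\mathcal T$ a *multi-type fragmentation tree*, as built by Stephenson [24] after the monotype construction of Haas and Miermont [12]. These trees are scaling limits of Markov branching trees [13, 14]. Stephenson found the Hausdorff dimension of their leaves, which is $d=1/|\alpha|$ in the conservative case. He also computed the moments of the height of a typical leaf, which is the exponential functional of a Markov additive process (MAP). Both quantities carry spectral information. The first moment of this height is $\mathbb E[\sum_n1/\lambda_n]$, and we will see that the number of eigenvalues below $\lambda$ grows like $\lambda^{d/(d+1)}$.

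Our main concern is a finer question, which is a basic one for any random geometry. Do neighbouring eigenvalues repel each other, as those of a random matrix do, or do they fall like independent points? Theorem 5.1 answers it, almost surely, under two hypotheses on the small dislocations. After normalisation, the spectrum seen from a uniformly chosen high frequency converges to a *Poisson process*. The reason is that the eigenfunctions are *localised*: for most $n$, the $n$-th one is carried by a single subtree with mass of order $1/n$. For Aldous' Brownian tree we obtain, for example,
$$\frac1n\#\Big\{m\le n:\ m\Big(\frac{\lambda_{m+1}}{\lambda_m}-1\Big)>s\Big\}\xrightarrow[n\to\infty]{}e^{-2s/3}\qquad\text{a.s.}$$

Earlier work on the spectrum of continuum random trees concerns the counting function. Croydon and Hambly proved Weyl's law for the Brownian tree [9] and for the stable trees [10], and Charmoy, Croydon and Hambly [8] studied the fluctuations around it. To our knowledge, the localisation and the local statistics are new even for the Brownian tree. The outcome is the one predicted by Berry and Tabor [5] for generic integrable systems. It is the opposite of the random matrix behaviour which Berestycki and Wong [4] conjecture for Liouville quantum gravity surfaces.

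The route from localisation to Poisson statistics comes from the theory of random Schrödinger operators: see Molchanov [20] and Minami [19], Germinet and Klopp [11] for almost sure spacing laws, and Aizenman and Warzel [1] for potentials on regular trees. Here there is no random potential to average over, and the disorder has to be extracted from the geometry. We do this in two ways.

- In a very short time, a fragment loses a random amount of mass. This rescales everything above it by a factor with a smooth distribution, and gives a weak form of Wegner's estimate [25]. A combinatorial argument, in the spirit of Parter's [22] for multiple eigenvalues, then gives a polynomial lower bound on all the gaps. On the real line, bounds for two eigenvalues were deduced from bounds for one by Klopp [16].
- Each long branch contains many almost bare segments. They act as barriers, in the manner of Simon and Spencer [23], and decouple the two sides to a precision better than any polynomial.

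Section 1 introduces the trees and their Laplacian. Sections 2, 3 and 4 deal respectively with Weyl's law, the gaps and the barriers. Section 5 states and proves the main theorem. The examples are checked in the Appendix.

*A remark on scope:* we do not treat fragmentations with erosion, with loss of mass at dislocations, or with finite dislocation measures.

*Notation:* the set of types is $[K]=\{1,\dots,K\}$. The law of the tree with initial type $i$ is $\mathbb P_i$, and we drop the index when a statement holds for all $i$. We write $\mu(f)$ for $\int f\,\mathrm d\mu$. The letters $C$ (large) and $c,\delta$ (small) denote positive constants which may change from line to line.

## 1. Multi-type fragmentation trees and their Laplacian

### 1.1 The fragmentation tree

We use the setting of [24]. Let $a=-\alpha\in(0,1)$. For $i\in[K]$, let $\nu_i$ be a measure on sequences $\bar{\mathbf s}=(s_n,i_n)_{n\ge1}$ of nonincreasing masses with types, such that $\int(1-s_1\mathbf 1_{\{i_1=i\}})\,\mathrm d\nu_i<\infty$. A fragment with mass $x$ and type $i$ splits into fragments $(xs_n,i_n)_{n\geq 1}$ at rate $x^{-a}\nu_i(\mathrm d\bar{\mathbf s})$.

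Throughout, there is no erosion, $\sum_n s_n=1$ holds $\nu_i$-a.e., and the chain of types of the tagged fragment is irreducible. We also assume that there are $p\in(0,1)$ and $\gamma\in(0,a]$ such that, for all $i$,
$$\int\sum_{n\ge2}s_n^p\,\mathrm d\nu_i<\infty,\tag{H1}$$
$$c\,r^{-\gamma}\le\nu_i(1-s_1>r)\le C\,r^{-\gamma}\quad\text{for all small }r.\tag{H2}$$

**Example 1.1.** These hypotheses hold, with $\gamma=a$, for the Brownian tree and the stable trees. They also hold for the scaling limits found in [13] for Ford's alpha model and Aldous' beta-splitting model.

Let $(\mathcal T,\rho,\mu)$ be the fragmentation tree, $ht$ its height function, $\zeta$ its total height, and $\mathcal T_w$ the set of descendants of a point $w$. We use the following facts from [24, Sections 2.2, 2.5 and 3.2].

- The tree is compact, $\mu$ is a probability measure, and $\zeta$ has some exponential moments.
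- At a stopping time or along a stopping line, the subtrees generated by the fragments are conditionally independent. The subtree of a fragment $(x,i)$ is a copy of $\mathcal T$ under $\mathbb P_i$, with distances multiplied by $x^a$ and measure multiplied by $x$. We call it a *fragmentation tree with mass $x$*.

In particular, for fragmentation trees with given masses $(x_v)$ and any $q>0$, Markov's inequality gives
$$\mathbb P[\text{one of them has height more than }h]\le C_q\,h^{-q/a}\sum_v x_v^q.\tag{1.1}$$

### 1.2 The spine and the side trees

The *spine* is the path from the root which follows the fragment of rank $1$ at each dislocation. We parametrise it by the time of the associated homogeneous fragmentation. Its mass and type at time $t$ are then $(e^{-\xi_t},J_t)$, where $(\xi,J)$ is a MAP: in type $i$, at rate $\nu_i(\mathrm d\bar{\mathbf s})$, $\xi$ jumps by $-\log s_1$ and $J$ becomes $i_1$. The corresponding point has height $\int_0^te^{-a\xi_s}\mathrm ds$.

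The other fragments born along the spine generate the *side trees of the first generation*. Given the spine and its dislocations, they are independent fragmentation trees. Their masses $x_v$ are at most $1/2$ and add up to $1$. By (H1) and the compensation formula,
$$\mathbb E\Big[\sum_v x_v^p\Big]\le C\int_0^\infty\mathbb E[e^{-p\xi_t}]\,\mathrm dt<\infty.\tag{1.2}$$

Repeating the decomposition gives side trees of all generations, with $\mathcal T$ itself as generation $0$. Masses are at least halved at each generation, so, for every $x>0$,
$$\text{the side trees with mass in }(x,2x]\text{ have total mass at most }1.\tag{1.3}$$

For $y<1$, let $\mathcal L(y)$ be the set of side trees with mass at most $y$ whose parent has mass greater than $y$. They are disjoint except at their roots, and their masses add up to $1$. Given their masses and types, they are independent fragmentation trees. By (1.2) and (1.3), for $0<\delta\le1-p$,
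$$\mathbb E\Big[\sum_{v\in\mathcal L(y)}x_v^{1-\delta}\Big]\le C\,\mathbb E\Big[\sum_{u:\,x_u>y}x_u^{1-\delta}\Big]\le Cy^{-\delta}.\tag{1.4}$$

Changes of type on the spine occur at a bounded rate. While $J=i$, the process $\xi$ evolves as a driftless subordinator $\xi^{(i)}$, whose Lévy measure $\Pi_i$ is the image of $\mathbf 1_{\{i_1=i\}}\nu_i$ by $-\log s_1$. By (H2), there is a constant $C_0$ such that, for small $r$,
$$\Pi_i((r,\infty))\le Cr^{-\gamma}\qquad\text{and}\qquad\Pi_i([r,C_0r])\ge cr^{-\gamma}.\tag{1.5}$$

**Lemma 1.2.**

(i) *For $t>0$ and $r\le1$, we have $\mathbb P[\xi_t>r]\le Ctr^{-\gamma}$.*

(ii) *For small $t$ and $0\le s\le t$, the laws of $\xi^{(i)}_{t^\gamma}$ and $\xi^{(i)}_{t^\gamma}+s$ are within $C\sqrt{s/t}$ in total variation.*

(iii) *For $t>0$, the law of $\xi_t$ is absolutely continuous.*

*Proof.* We have $\mathbb E[\xi_t\wedge r]\le\mathbb E[\sum_{s\le t}(\Delta\xi_s\wedge r)]\le Ctr^{1-\gamma}$, which gives (i).

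For (ii), let $tY$ be the sum of the jumps of $\xi^{(i)}$ of size at most $t$, up to time $t^\gamma$. It is independent of the other jumps, and $\mathbb E[Y]\le C$. For $|u|\ge1$, the jumps with size in $[t/(C_0|u|),t/|u|]$ show that $|\mathbb E[e^{\mathrm iuY}]|\le e^{-c|u|^\gamma}$. Hence $Y$ has a density $f$ with $\|f'\|_\infty\le C$. For $\theta\le1\le R$ we get $\|f-f(\cdot-\theta)\|_1\le CR\theta+C/R$. Take $\theta=s/t$ and $R=\theta^{-1/2}$.

This also shows that $\xi^{(i)}$ has a density at all positive times. Point (iii) follows by conditioning on $J$. ∎

### 1.3 The Laplacian of a measured tree

Let $T$ be a compact $\mathbb R$-tree with root $\rho$ and a finite measure $\mu$. Let $H(T)$ be the Hilbert space of functions $f(x)=\int_{[\![\rho,x]\!]}f'\,\mathrm{d\,len}$ with $f'\in L^2(\mathrm{len})$. Its scalar product is $\mathcal E(f,g)=\int f'g'\,\mathrm{d\,len}$, and we write $\mathcal E(f)=\mathcal E(f,f)$. The Cauchy–Schwarz inequality gives
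$$|f(x)-f(x')|^2\le d(x,x')\,\mathcal E(f).\tag{1.6}$$

The relation $\mathcal E(Gf,g)=\mu(fg)$ defines a nonnegative operator $G$ on $H(T)$, with trace $\mu(ht)$. Its eigenvalues $g_1\ge g_2\ge\cdots$ are the $1/\lambda_n$. To avoid confusion we call the $g_n$ the *Green eigenvalues*. The positive ones are also the positive eigenvalues of the kernel $ht(x\wedge x')$ on $L^2(\mu)$, that is, of the operator
$$G^*=\int\mathbf 1_{T_w}\otimes\mathbf 1_{T_w}\,\mathrm{len}(\mathrm dw).$$

We will use three elementary facts. The first two follow from the min-max principle, applied to $G$ or to $G^*$.

**(a)** Restricting the two quadratic forms to a closed subspace decreases each $g_n$. If the subspace has codimension $r$, the new $n$-th value is at least $g_{n+r}$.

**(b)** Increasing the measure, or the lengths, increases each $g_n$ by an amount between $0$ and the increase of $\mu(ht)$. Moreover, $\sum_ng_n$ is at most the mass of $T$ times its height.

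**(c)** The functions which vanish at a point $w$ form a direct sum indexed by the components of $T\setminus\{w\}$. This sum is orthogonal for both forms.

We call $k_n=\lambda_n^{1/(1+a)}$ the $n$-th *frequency*. Rescaling $\mathcal T$ to mass $x$ divides its frequencies by $x$. We let $N(k)=\#\{n:k_n\le k\}$, and write $N_v$ for the same function for a side tree $v$. By (b),
$$N(k)\le\zeta k^{1+a}.\tag{1.7}$$

A *mode* is an eigenfunction normalised by $\mathcal E(\phi)=1$. Its *weight* is the probability measure $\phi^2\mu/\mu(\phi^2)$. The modes of a side tree are extended by zero to all of $\mathcal T$.

## 2. Weyl's law

**Proposition 2.1.** *There are constants $c_*>0$ and $\delta>0$, independent of the initial type, such that $\mathbb E|N(k)-c_*k|\le Ck^{1-\delta}$ for all $k>0$.*

The proof uses the renewal method, as in [9, 10]. We first show that the spine contributes few frequencies.

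**Lemma 2.2.** *Let $D(k)=N(k)-\sum_vN_v(k)$, where the sum is over the first generation. Then $D(k)\ge0$, and $\mathbb E[D(k)]\le Ck^{1-\delta}$ for $k\ge1$.*

*Proof.* Restricting to the functions which vanish on the spine shows that $D\ge0$.

Let $\lambda=k^{1+a}$. Say that a side tree of the first generation is *large* if its mass is at least $1/k$, or if its mass times its height is at least $1/(2\lambda)$. Let $\beta$ be the number of large trees and $m$ the total mass of the others. By (1.2) and Markov's inequality,
$$\mathbb E[\beta]\le Ck^p\qquad\text{and}\qquad\mathbb E[m]\le Ck^{p-1}.$$

Let $n=1+\lfloor\sqrt{2\lambda\zeta m}\rfloor$. With at most $2n$ points, we can cut the spine into open segments which have length at most $\zeta/n$ and carry small trees of total mass at most $m/n$. Require $f$ to vanish at these points and at the roots of the large trees. The resulting space is the orthogonal sum of the spaces of the large trees and of one further space $H'$.

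Write $f\in H'$ as $f_0+f_1$, where $f_0$ is constant on each side tree and $f_1$ vanishes on the spine. By (1.6), $\mu(f_0^2)\le\zeta mn^{-2}\mathcal E(f_0)$ and $\mu(f_1^2)\le\mathcal E(f_1)/(2\lambda)$. Since $\mathcal E(f)=\mathcal E(f_0)+\mathcal E(f_1)$, we get
$$\mu(f^2)\le\Big(\frac{\zeta m}{n^2}+\frac1{2\lambda}\Big)\mathcal E(f).$$
The factor is less than $1/\lambda$, so $H'$ has no frequency in $[0,k]$. By (a), $D(k)\le\beta+2n$. Finally, $\mathbb E[n]\le1+Ck^{(a+p)/2}$ by the Cauchy–Schwarz inequality. ∎

*Proof of Proposition 2.1.* Pick a leaf according to $\mu$. Let $e^{-S_n}$ and $Z_n$ be the mass and the type of the side tree of generation $n$ which contains it. Then $(S_n,Z_n)$ is a Markov random walk. Its steps are at least $\log2$, and they have an exponential moment by (1.2). They are absolutely continuous, by Lemma 1.2(iii) and the compensation formula.

Set $z_i(t)=e^{-t}\mathbb E_i[N(e^t)]$ and $r_i(t)=e^{-t}\mathbb E_i[D(e^t)]$. Then
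$$z_i(t)=r_i(t)+\mathbb E_i[z_{Z_1}(t-S_1)].$$
By (1.7) and Lemma 2.2, we have $z_i(t)\le Ce^{at}$ and $0\le r_i(t)\le Ce^{-\delta|t|}$.

Fix a type $j$ which a fragment of rank at least $2$ can have, and let $\tau=\min\{n\ge1:Z_n=j\}$. By irreducibility, $\tau$ has a geometric tail. Thus $S_\tau$ has an exponential moment, and it is absolutely continuous. Iterating up to $\tau$ gives
$$z_i(t)=\tilde r_i(t)+\mathbb E_i[z_j(t-S_\tau)],\qquad\text{with}\quad0\le\tilde r_i(t)\le Ce^{-\delta|t|}.$$
For $i=j$ this is an ordinary renewal equation. The bound on $z_j$ shows that $z_j=\tilde r_j*U$, where $U$ is the renewal measure.

We now use Stone's decomposition [2, Theorem VII.2.10]. For a spread-out step distribution with mean $m$ and an exponential moment, it states that $U=u_1(x)\mathrm dx+U_2$, where $u_1$ is bounded, $u_1(x)=1/m+O(e^{-\delta x})$ and $U_2([x,\infty))=O(e^{-\delta x})$. Hence $z_j(t)=c_*+O(e^{-\delta t})$, with $c_*=m^{-1}\int\tilde r_j$. This constant is positive, since otherwise $z_j$ would vanish almost everywhere. The same expansion follows for all types, so that
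$$|\mathbb E_i[N(k)]-c_*k|\le Ck^{1-\delta}\qquad\text{and}\qquad \mathbb E_i[N(k)]\le Ck\qquad\text{for all }k>0.$$

It remains to prove concentration, for $k>1$. Let $0<\sigma\le1/10$, and condition on the masses and types in $\mathcal L(k^{\sigma-1})$. By (1.7),
$$\sum_{v\in\mathcal L(k^{\sigma-1})}\mathbb E[N_v(k)^2\mid\text{masses and types}]\le C\sum_v(x_vk)^{2+2a}\le Ck^{1+3\sigma}.\tag{2.1}$$
So $N'=\sum_{v\in\mathcal L(k^{\sigma-1})}N_v(k)$ has conditional variance at most $Ck^{1+3\sigma}$. Its conditional mean is within $C\sum_v(x_vk)^{1-\delta}$ of $c_*k$, and this error has expectation at most $Ck^{1-\sigma\delta}$ by (1.4). Thus $\mathbb E|N'-c_*k|\le Ck^{1-\delta}$ for a smaller $\delta$. Since $N(k)\ge N'$, the estimate of $\mathbb E[N(k)]$ completes the proof. ∎

We record two consequences. Markov's inequality on a grid and the monotonicity of $N$ give, with a smaller $\delta$,
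$$\mathbb P\Big[\sup_{k\le L}|N(k)-c_*k|>L^{1-\delta}\Big]\le CL^{-\delta}.\tag{2.2}$$
Moreover, for any event $\Omega$,
$$\mathbb E[N(L)\mathbf 1_\Omega]\le CL\big(\mathbb P[\Omega]+L^{-\delta}\big).\tag{2.3}$$

## 3. A lower bound on the gaps

**Proposition 3.1.** *There is a constant $A_0$ such that, for $L\ge2$,*
$$\mathbb P\big[\exists n:\ k_{n+1}\le L\text{ and }k_{n+1}-k_n\le L^{-A_0}\big]\le C/L.$$
*In particular, the spectrum is almost surely simple.*

### 3.1 Avoiding a given value

**Lemma 3.2.** *Let $\kappa\in(0,1]$, and let $B$ be a deterministic measured tree with height at most $a\kappa/32$. Build a tree $U$ by grafting $m\ge1$ independent fragmentation trees, with given masses and types, at one point $v$ of $B$. Assume that $U$ has mass at most $1$. Then, for all $E\ge\kappa$, $n\ge1$ and $\varepsilon>0$,*
$$\mathbb P\big[|g_n(U)-E|\le\varepsilon\big]\le Cm\kappa^{-1}\varepsilon^\delta,$$
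*where $C$ and $\delta$ depend only on $a$ and $(\nu_i)$.*

*Proof.* Define $t$ by $\varepsilon=t^{1+\gamma/4}$, and let $\tau=t^\gamma$. We may assume that $t$ is small and that $\tau\le a\kappa/16$, since otherwise the bound is trivial. Write $h$ for the height of $B$, and $(x_j,i_j)_{j\le m}$ for the given masses and types.

*A model tree.* Let $T_1,\dots,T_m$ be independent fragmentation trees with mass $1$ and types $i_1,\dots,i_m$. For $\mathbf z\in[0,\infty)^m$, build a tree $\widehat U(\mathbf z)$ from $B$ as follows.

- Put an atom of mass $\sum_jx_j(1-e^{-z_j})$ at $v$.
- For each $j$, attach at $v$ a massless segment of length $x_j^a\tau$. At its other end, graft $T_j$ rescaled to mass $x_je^{-z_j}$.

Let $\hat g(\mathbf z)$ be the $n$-th Green eigenvalue of $\widehat U(\mathbf z)$. Let $\mathbf Z$ be independent of the $T_j$, with independent coordinates $Z_j$ distributed as $\xi^{(i_j)}_\tau$.

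*Comparison with $U$.* Run the $m$ spines of $U$ up to time $\tau$. By Lemma 1.2(i), outside an event of probability $Cmt^\delta$, no spine changes type and each has $\xi_\tau\le t^{1-\gamma/8}$. We couple the two constructions so that, in this case, the values of $\xi_\tau$ are the $Z_j$, and the subtrees above time $\tau$ are the rescaled $T_j$. The side trees born before time $\tau$ then have total mass at most $t^{1-\gamma/8}$. We pass from $U$ to $\widehat U(\mathbf Z)$ in three steps.

1. Collapse each of these side trees to an atom at its root. By (b), $g_n$ moves by at most the sum of their masses times their heights. This sum has conditional mean at most $Ct^{(1-\gamma/8)(1+a)}\le Ct^{1+3\gamma/4}$. It is therefore at most $t^{1+\gamma/2}$, outside an event of probability $Ct^{\gamma/4}$.
2. Stretch the initial part of the $j$-th spine to length $x_j^a\tau$. By (b), $g_n$ moves by at most $\tau t^{1-\gamma/8}$.
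3. Move the new atoms to $v$. By (1.6), this changes $\mu(f^2)$ by at most $C\sqrt\tau\,t^{1-\gamma/8}\mathcal E(f)$. So $g_n$ moves by at most $Ct^{1+3\gamma/8}$.

We conclude that $\mathbb P[|g_n(U)-\hat g(\mathbf Z)|>\varepsilon]\le Cmt^\delta$.

*Moving the eigenvalue.* Let $s\in[0,1]$ and $\mathbf 1=(1,\dots,1)$. To go from $\widehat U(\mathbf z)$ to $\widehat U(\mathbf z+s\mathbf 1)$, first multiply the lengths in the $T_j$ by $e^{-as}$. This replaces $G^*$ by $e^{-as}G^*+(1-e^{-as})G_0^*$, where $G_0^*$ is the contribution of the other lengths and has norm at most $h+\tau$. Then decrease the masses in the $T_j$, and add a mass of at most $s$ at $v$. Therefore
$$\hat g(\mathbf z+s\mathbf 1)\le e^{-as}\hat g(\mathbf z)+s(2h+\tau).$$
If $\hat g(\mathbf z)\ge\kappa/2$, the right-hand side is at most $\hat g(\mathbf z)-a\kappa s/8$.

Let $\mathcal A=\{\mathbf z:|\hat g(\mathbf z)-E|\le2\varepsilon\}$, and note that $2\varepsilon\le\kappa/2$. For every $\mathbf z$, the set of $s\in[0,1]$ with $\mathbf z+s\mathbf 1\in\mathcal A$ thus has diameter at most $C\varepsilon/\kappa$. Given the $T_j$, Lemma 1.2(ii) yields
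$$\mathbb P[\mathbf Z\in\mathcal A]\le\mathbb P[\mathbf Z+s\mathbf 1\in\mathcal A]+Cm\sqrt{s/t}\qquad(0\le s\le t).$$
Averaging over $s\in[0,t^{1+\gamma/8}]$ gives $\mathbb P[\mathbf Z\in\mathcal A]\le C\kappa^{-1}t^{\gamma/8}+Cmt^{\gamma/16}$. ∎

### 3.2 Proof of Proposition 3.1

Set $\kappa=L^{-2}$, $h=a\kappa/64$ and $y=h^{2/a}/L$. Apply (1.1), with $q=2$, to the fragments stopped when their mass first becomes at most $y$. We find that, outside an event of probability $C/L$,
$$\zeta\le L,\quad\text{and the subtree of every fragment of mass at most }y\text{ has height at most }h.\tag{3.1}$$
We work on this event. Frequencies in $[0,L]$ correspond to Green eigenvalues in $[\kappa,L]$. Two such frequencies within $L^{-A_0}$ of each other give Green eigenvalues within $\varepsilon=2L^{3-A_0}$.

Let $\mathcal S$ be the closure of $\{w:\mu(\mathcal T_w)>y\}$. It is a union of at most $1/y$ paths from the root. We turn it into a finite combinatorial tree, whose vertices are its root, its leaves, its branch points and its points with height in $h\mathbb N$. There are at most $(3+L/h)/y$ vertices.

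Suppose that $I=[g_{n+1},g_n]\subset[\kappa,\infty)$ has length at most $\varepsilon$. Let $u$ be a vertex. By (a) and (c), some component of $\mathcal T\setminus\{u\}$ has a Green eigenvalue in $I$, when functions are required to vanish at $u$. This component meets $\mathcal S$, because the others have height at most $h<\kappa$. Draw an arrow from $u$ to its neighbour in that component.

There are more vertices than edges, so some edge $uv$ carries two opposite arrows. Say that $u$ is the parent of $v$. Let $U$ be the component of $\mathcal T\setminus\{u\}$ which contains $v$, rooted at $u$. Let $V$ be the component of $\mathcal T\setminus\{v\}$ which contains $u$. Both $U$ and $V$ have a Green eigenvalue in $I$. By (a) and (b), these two eigenvalues have ranks at most $L^3$.

We bound the probability of this for each $v$. The tree $U$ consists of the subtrees of the $m\le1/y$ fragments with mass greater than $y$ which start from $v$, and of a remainder $B$. By (3.1), $B$ has height at most $2h=a\kappa/32$. In particular, $m\ge1$.

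The vertices with $m\ge1$ occur at times in $h\mathbb N$, or when a dislocation creates at least two fragments with mass greater than $y$. They can thus be listed along stopping times. At such a time, condition on the past, and on the future of all the fragments other than these $m$. Then $B$ and $V$ are fixed, while the $m$ subtrees are independent fragmentation trees. If $B$ has height at most $2h$, we can apply Lemma 3.2, with $E$ equal to any Green eigenvalue of $V$ in $[\kappa,\infty)$.

Summing over the vertex and the two ranks, the probability in the proposition is at most
$$\frac CL+\frac{3+L/h}{y}\cdot L^6\cdot\frac{C\varepsilon^\delta}{y\kappa}.$$
This is $O(1/L)$ if $A_0$ is large enough. A multiple eigenvalue would make the event occur for all large $L$, so it has probability zero. ∎

From now on $\phi_n$ is the $n$-th mode of $\mathcal T$, which is defined up to its sign.

## 4. Barriers

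When a tree is grafted on another one, a mode $\phi$ of the first feels the second only through its flux at the root, which is $\lambda\mu(\phi)$. We show that this flux is extremely small for most modes.

**Proposition 4.1.** *There is $\delta>0$ such that, for all $B>0$ and $L\ge2$,*
$$\mathbb E\big[\#\{n:k_n\le L,\ |\mu(\phi_n)|>L^{-B}\}\big]\le C_BL(\log L)^{-\delta}.$$

It is enough to count the modes with $L/2<k_n\le L$, for $L$ large. Indeed, one can then apply the result with $2B$ to each dyadic range above $\sqrt L$, and use $\mathbb E[N(\sqrt L)]\le C\sqrt L$. We set
$$\Lambda=L^{1+a},\quad y=\Lambda^{-1/(1+\gamma)},\quad r=y^\gamma,\quad b=(\log L)^{(1-\gamma)/4},\quad M=\big\lceil e^{2\sqrt{\log L}}\big\rceil.$$
Thus $\Lambda yr=1$, and $y^a\le r$ because $\gamma\le a$.

### 4.1 Finding barriers on the spine

Cut the beginning of the spine into $M$ consecutive blocks of duration $(b+1)r$. A block is *good* if the following three conditions hold.

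- In its last $r$ units of time, $\xi$ has a jump with size in $[y,C_0y]$.
- The other jumps in the block add up to at most $y/b$.
- The side trees born at the distinguished jump have heights at most $C_1r$.

These side trees have total mass at most $C_0y$. By (1.1) with $q=1$, we can choose the constant $C_1$ so that the third condition has conditional probability at least $1/2$.

Let $\vartheta=cb^{-2/(1-\gamma)}$, with $c$ small. By (1.5), the jumps of $\xi^{(i)}$ smaller than $\vartheta y$ in a block have mean sum at most $y/(2b)$. Their sum is therefore at most $y/b$ with probability at least $1/2$. In the Poisson process which drives type $i$, the atoms which give a larger jump or a change of type are independent of these. Their mean number in a block is at most $Cb\vartheta^{-\gamma}=o(\sqrt{\log L})$. Among them, those which preserve the type and are as in the first condition have mean number at least $c$.

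Consequently, given the previous blocks, a block is good with probability at least $e^{-\sqrt{\log L}}$. We call *neck* the union of the $M$ blocks and of the side trees born in them. Outside an event of probability $O(e^{-\sqrt{\log L}})$, the following hold.

1. The number $m$ of good blocks is at least $\frac12e^{\sqrt{\log L}}$, by comparison with a binomial variable.
2. At the end of the neck, $\xi\le M^{2/\gamma}y$, by Lemma 1.2(i). This also bounds the mass of the neck.
3. The neck has height at most $M^{3/\gamma}r$, by (1.1) with $q=1$.
4. We have $\zeta\le L$, and $|N(k)-c_*k|\le L^{1-\delta}$ for all $k\le L$, by (2.2).

By (2.3), the exceptional event can be ignored. The rest of the proof is deterministic.

### 4.2 Decay across the barriers

Let $w_1,\dots,w_m$ be the points of the spine where the distinguished jumps occur, in increasing order. Let $D_j=(\mathcal T\setminus\mathcal T_{w_j})\cup\{w_j\}$, and equip $H(D_j)$ with the norm $\|f\|^2=\mathcal E(f)+\Lambda\mu(f^2)$.

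Let $f_j$ minimise this norm under the constraint $f(w_j)=1$. Consider the function which rises linearly from $0$ to $1$ along the spine during the $br$ units of time before $w_j$, and is constant on side trees. This part of the spine has length at least $br/2$ and carries a mass at most $y/b$. Hence
$$\|f_j\|^2\le3/(br).\tag{4.1}$$

For $j\ge2$, the side trees born at $w_{j-1}$ lie in $D_j$. They have mass at least $y/4$ and are within distance $C_1r$ of $w_{j-1}$. Averaging (1.6) over them gives
$$f(w_{j-1})^2\le8y^{-1}\mu(f^2)+2C_1r\,\mathcal E(f)\le Cr\|f\|^2\qquad(f\in H(D_j)).\tag{4.2}$$

The function $f_j$ is orthogonal to the subspace $\{f\in H(D_j):f(w_j)=0\}$. Let $(e_l)$ be an orthonormal basis of this subspace which diagonalises the form $\Lambda\mu(fg)$, with eigenvalues $\omega_{j,l}\in[0,1]$. By the min-max principle, (b) and the bounds on the neck,
$$\sum_l\omega_{j,l}\le M^{5/\gamma}.\tag{4.3}$$
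The numbers $\beta_l=\Lambda\mu(f_je_l)$ satisfy $\sum_l\beta_l^2\le\|f_j\|^2$.

Let $\phi$ be a mode of $\mathcal T$ with frequency in $(L/2,L]$ and eigenvalue $\lambda$. Set $z=\Lambda/(\Lambda+\lambda)\in[1/2,1)$. Test the eigenvalue equation against $e_l$, extended by zero. If $z$ is not one of the $\omega_{j,l}$, this gives
$$\phi|_{D_j}=\phi(w_j)\Big(f_j+\sum_l\frac{\beta_l}{z-\omega_{j,l}}\,e_l\Big).\tag{4.4}$$
In particular, for $j\ge2$ we have $\phi(w_{j-1})=F_j(z)\,\phi(w_j)$, where
$$F_j(z)=f_j(w_{j-1})+\sum_l\frac{\beta_le_l(w_{j-1})}{z-\omega_{j,l}}.$$
By (4.1), (4.2) and the Cauchy–Schwarz inequality,
$$|f_j(w_{j-1})|+\sum_l|\beta_le_l(w_{j-1})|\le Cb^{-1/2}.$$

The weak type inequality for the Hilbert transform [17] states that the set $\{z\in\mathbb R:|\sum_lc_l/(z-\omega_l)|>t\}$ has Lebesgue measure at most $Ct^{-1}\sum_l|c_l|$. It follows that
$$\int_0^2|F_j(z)|^{1/2}\,\mathrm dz\le Cb^{-1/4}.\tag{4.5}$$

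We transfer this bound to the spectrum. Let $\chi$ be the measure which gives mass $1/L$ to the value $z$ of each mode with frequency in $(L/2,L]$. Let $\eta=M^{-10/\gamma}=L^{-o(1)}$. Since $z$ is a bi-Lipschitz function of $k/L$, property 4 shows that $\chi(I)\le C|I|$ for every interval $I$ of length $|I|\geq\eta^2$.

Let $\mathcal B$ be the set of $z\in[1/2,1]$ within distance $\eta$ of some $\omega_{j,l}$. By (4.3), it is covered by $3M^{1+5/\gamma}$ intervals of length $2\eta$. Thus $\chi(\mathcal B)\le C/M$.

If $z\in[1/2,1]\setminus\mathcal B$ and $|z'-z|\le\eta^2$, then $|F_j(z)|\le|F_j(z')|+Cb^{-1/2}$. Cutting $[1/2,1]$ into intervals of length $\eta^2$ and using (4.5), we obtain
$$\int_{\mathcal B^c}\frac1{m-1}\sum_{j=2}^m|F_j|^{1/2}\,\mathrm d\chi\le Cb^{-1/4}.$$
So, for all but $CLb^{-1/4}$ of our modes, $z\notin\mathcal B$ and the integrand is at most $1/2$. For such a mode, the inequality between the arithmetic and geometric means gives
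$$|\phi(w_1)|=|\phi(w_m)|\prod_{j=2}^m|F_j(z)|\le\sqrt L\;4^{1-m}.$$
By property 1, this is smaller than any power of $1/L$. By (4.4), so is $\|\phi|_{D_1}\|\le(1+\eta^{-1})\|f_1\|\,|\phi(w_1)|$.

Finally, test the eigenvalue equation against $f_1$, extended by $1$ on $\mathcal T_{w_1}$. This gives
$$\lambda\mu(\phi)=\mathcal E(\phi|_{D_1},f_1)+\lambda\int_{D_1}\phi\,(1-f_1)\,\mathrm d\mu.$$
The right-hand side is at most $\|\phi|_{D_1}\|(2\|f_1\|+\sqrt\Lambda)$ in absolute value. Hence $|\mu(\phi)|\le L^{-B}$ for large $L$, and Proposition 4.1 is proved. ∎

## 5. Localisation and Poisson statistics

We can now state the main result.

**Theorem 5.1.** *Let $\mathcal T$ be the tree of an irreducible and conservative multi-type fragmentation, without erosion and with index $\alpha=-a\in(-1,0)$. Assume (H1) and (H2). Let $\lambda_n$ be the eigenvalues of its Laplacian, and $k_n=\lambda_n^{1/(1+a)}$. There are constants $c_*,\delta>0$ such that, for every initial type, the following hold almost surely.*

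(i) *The eigenvalues are simple, and $\#\{n:k_n\le k\}=c_*k+O(k^{1-\delta})$ as $k\to\infty$.*

(ii) *For every $\varepsilon>0$, there is a deterministic $R<\infty$ with the following property. The set of $n$ such that one subtree with mass at most $R/n$ carries a proportion at least $1-\varepsilon$ of $\phi_n^2\mu$ has lower density at least $1-\varepsilon$.*

(iii) *Given $\mathcal T$, let $U_L$ be uniform on $[0,L]$. As $L\to\infty$, the point process $\sum_n\delta_{k_n-U_L}$ converges in distribution, for the vague topology, to a Poisson process on $\mathbb R$ with intensity $c_*$.*

(iv) *For all $s>0$,*
$$\frac1n\#\Big\{m\le n:\ m\Big(\frac{\lambda_{m+1}}{\lambda_m}-1\Big)>s\Big\}\xrightarrow[n\to\infty]{}e^{-s/(1+a)}.$$

Point (i) follows from Proposition 3.1, and from (2.2) with the Borel–Cantelli lemma along powers of $2$. For the other points, we first show that most modes of $\mathcal T$ are very close to modes of small independent subtrees.

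### 5.1 Decoupling

**Lemma 5.2.** *For every $A>0$, there is $B$ such that the following holds for large $L$. Assume that $\zeta\le L$. Let $\psi_1,\dots,\psi_m$ be orthonormal modes of disjoint side trees, with frequencies at most $L$ and with $|\mu(\psi_j)|\le L^{-B}$. Then there are distinct indices $n(j)$ such that $k_{n(j)}$ is within $L^{-A}$ of the frequency of $\psi_j$.*

*If moreover the frequencies of $\mathcal T$ in $[0,2L]$ are $(2L)^{-A_0}$-separated, then the weights of $\psi_j$ and $\phi_{n(j)}$ are within $L^{-A}$ in total variation.*

*Proof.* Let $v_j$ be the root of the side tree of $\psi_j$, and $d_j$ the Green eigenvalue of $\psi_j$. Thus $d_j\ge L^{-2}$. For $f\in H(\mathcal T)$, the function $f-f(v_j)$ is a test function on this side tree. Therefore
$$\mathcal E(G\psi_j-d_j\psi_j,f)=f(v_j)\,\mu(\psi_j).$$
By (1.6), the residual $G\psi_j-d_j\psi_j$ has norm at most $L^{1/2-B}$. Also, $m\le N(L)\le L^3$.

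Let $P$ be the orthogonal projection on the span of the $\psi_j$, and $\Delta=\sum_jd_j\psi_j\otimes\psi_j$. The operator $Q=GP-\Delta$ has norm at most $L^{2-B}$. The operator $G'=\Delta+(1-P)G(1-P)$ is compact and nonnegative, and it has the $d_j$ among its eigenvalues. Since $G-G'=Q+Q^{\dagger}(1-P)$, where $Q^\dagger$ is the adjoint of $Q$, the ordered eigenvalues of $G$ and $G'$ differ by at most $2L^{2-B}$. This gives the first claim for $B$ large.

Under the separation assumption, the rest of the spectrum of $G$ is at distance at least $cL^{-A_0-3}$ from $d_j$. The component of $\psi_j$ orthogonal to $\phi_{n(j)}$ then has norm at most $CL^{A_0+4-B}$. The second claim follows, because $\mu(f^2)\le L\mathcal E(f)$ and $\mu(\psi_j^2)\ge L^{-2}$. ∎

For $\sigma\in(0,1/10]$, let $\mathcal V_L$ be the set of trees in $\mathcal L(L^{\sigma-1})$ with mass at least $L^{\sigma/2-1}$. By (1.4), the other trees in $\mathcal L(L^{\sigma-1})$ have expected total mass at most $CL^{-\sigma(1-p)/2}$. Hence
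$$\mathbb P\Big[\sum_{v\in\mathcal V_L}x_v<1-L^{-\delta}\Big]\le CL^{-\delta}.\tag{5.1}$$
From now on, constants may depend on $\sigma$ and on $A$.

**Proposition 5.3.** *Fix $\sigma$ and $A$. Consider the modes of $\mathcal T$, and those of the trees in $\mathcal V_L$, with frequencies at most $L$. There is a partial matching between the two families such that matched modes have frequencies within $L^{-A}$, and weights within $L^{-A}$ in total variation. The number $X_L$ of unmatched modes satisfies*
$$\mathbb P\big[X_L>CL(\log L)^{-\delta}\big]\le CL^{-\delta}\qquad\text{and}\qquad\mathbb E[X_L]\le CL(\log L)^{-\delta}.$$

*Proof.* Take $B$ from Lemma 5.2. Condition on the masses and types in $\mathcal V_L$, outside the event in (5.1). By Proposition 2.1, the number of modes in the second family has mean $c_*L+O(L^{1-\delta})$.

Rescaling a tree to mass $x$ multiplies $\mu(\psi)$ by $x^{1+a/2}\le1$. We can thus apply Proposition 4.1 to each tree, with cut-off $x_vL\ge L^{\sigma/2}$ and exponent $2B/\sigma$. It shows that the number of modes in the second family with $|\mu(\psi)|>L^{-B}$ has mean at most $CL(\log L)^{-\delta}$.

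By (2.1) and Chebyshev's inequality, both numbers are within $L^{3/4}$ of their means, outside an event of probability $CL^{-1/5}$. Outside a further event of probability $CL^{-\delta}$, the assumptions of Lemma 5.2 on $\mathcal T$ hold, and $N(L)$ and $N(L+1)$ are both $c_*L+O(L^{1-\delta})$.

Apply the lemma to the modes with $|\mu(\psi)|\le L^{-B}$, and discard the pairs with $k_{n(j)}>L$. This gives the first bound. On the exceptional events we use the empty matching. Since $X_L\le2N(L)$, the second bound follows from (2.3). ∎

By the Borel–Cantelli lemma, events of probability $O(L^{-\delta})$ occur only finitely often along $L=l^\beta$, $l\in\mathbb N$, if $\beta$ is large. Consecutive terms of this sequence have ratio tending to $1$. It is therefore enough to prove the almost sure statements along it, and we do so without further mention.

### 5.2 Localisation

*Proof of Theorem 5.1(ii).* Let $Y(L,R,\varepsilon)$ be the number of modes of $\mathcal T$ with frequency at most $L$ whose weight gives less than $1-\varepsilon$ to every side tree with mass at most $R/L$. Set
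$$F(L,R,\varepsilon)=\max_iL^{-1}\mathbb E_i[Y(L,R,\varepsilon)].$$
If $L\le R$, then $F(L,R,0)=0$, because $\mathcal T$ itself counts as a side tree.

We use Proposition 5.3 with $\sigma=1/10$ and $A=1$. For a tree $v\in\mathcal V_L$ rescaled to mass $1$, the cut-off $L$ becomes $L'=x_vL$, and the mass $R/L$ becomes $R/L'$. Since $\sum_vx_v\le1$, we get
$$F(L,R,\varepsilon+1/L)\le C(\log L)^{-\delta}+\sup_{L^{\sigma/2}\le L'\le L^\sigma}F(L',R,\varepsilon).$$
Iterate this as long as the cut-off is greater than $R$. Its logarithm is divided by at least $10$ at each step. The sums of the two kinds of errors are thus dominated by their last terms. For $R$ large, we obtain
$$\sup_LF(L,R,2/R)\le C(\log R)^{-\delta}.$$

Apply this bound to each tree in $\mathcal V_L$, given the masses and types. The total number of their badly localised modes has conditional mean at most $CL(\log R)^{-\delta}$. Its conditional variance is at most $CL^{1+3\sigma}$, by (2.1). With Proposition 5.3, this gives
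$$\limsup_{L\to\infty}L^{-1}Y(L,R,3/R)\le C(\log R)^{-\delta}\qquad\text{a.s.}$$
For large $L$, the inequality $k_n\le L$ implies $R/L\le2c_*R/n$. Taking $R$ large completes the proof. ∎

### 5.3 The mean spectrum at small scales

A window which is microscopic for $\mathcal T$ is far smaller than the mean spacing of a tree in $\mathcal V_L$. We need to know that the mean spectrum is still flat at such scales.

**Lemma 5.4.** *Let $h$ be a Lipschitz function with compact support, and $A>0$. As $L\to\infty$, uniformly in $\varepsilon\in[L^{-A},1]$,*
$$\int_0^{L/2}\Big|\,\mathbb E\Big[\sum_nh\Big(\frac{k_n-u}{\varepsilon}\Big)\Big]-c_*\varepsilon\int h\,\Big|\,\mathrm du=o(\varepsilon L).$$

*Proof.* Let $\sigma=1/10$ and $y=L^{\sigma-1}$. Let $\Xi$ be the point measure formed by the frequencies of all the trees in $\mathcal L(y)$.

Apply Proposition 5.3 with exponent $A+1$. In $L^1(\mathrm du)$, a matched pair makes a difference of at most $CL^{-A-1}$, and an unmatched frequency contributes at most $C\varepsilon$. The trees outside $\mathcal V_L$ have on average $o(L)$ frequencies in $[0,L]$. We can therefore replace the spectrum of $\mathcal T$ by $\Xi$. It then suffices to show that $\mathbb E[\Xi]$ has a density $\varphi$ such that
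$$\int_0^L|\varphi(k)-c_*|\,\mathrm dk=o(L).\tag{5.2}$$

Let $p_{ij}$ be the density of $S_1$ on the event $\{Z_1=j\}$ under $\mathbb P_i$, with the notation of Section 2. Pick a tree $v\in\mathcal L(y)$ with probability equal to its mass. On the event that its type is $j$, the variable $\log(y/x_v)$ has density
$$q_j(s)=\mathbf 1_{\{s\ge0\}}\,\mathbb E\Big[\sum_{w:\,x_w>y}x_w\,p_{i_wj}\big(s+\log(x_w/y)\big)\Big],$$
where the sum is over side trees and $i_w$ is the type of $w$.

These densities form a relatively compact subset of $L^1(\mathbb R)$ as $y$ varies. Indeed, by (1.2) and (1.3), the terms with $x_w>Ry$ have total integral at most $CR^{p-1}$. The other terms have coefficients adding up to at most $1+\log_2R$. They involve only the functions $\mathbf 1_{[0,\infty)}\,p_{ij}(\cdot+t)$ with $0\le t\le\log R$, and these form a compact set.

Let $m_j=\mathbb E_j[\sum_nk_n^{-1}\delta_{\log k_n}]$. By Proposition 2.1, this measure gives a bounded mass to unit intervals, and $m_j(t+\cdot)$ converges vaguely to $c_*$ times Lebesgue measure as $t\to\infty$. Consequently,
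$$\int_t^{t+1}\Big|(m_j*q)(s)-c_*\int q\,\Big|\,\mathrm ds\xrightarrow[t\to\infty]{}0$$
for every continuous $q$ with compact support. By approximation, this holds uniformly for $q$ in a compact subset of $L^1$.

By scaling, $\mathbb E[\Xi]$ has density $\varphi(k)=\sum_j(m_j*q_j)(\log(yk))$. Since $\sum_j\int q_j=1$ and $yL\to\infty$, the integral in (5.2) over $[\theta L,L]$ is $o(L)$ for every $\theta>0$. The integral over $[0,\theta L]$ is at most $C\theta L$. This proves (5.2). ∎

### 5.4 The Poisson limit

*Proof of Theorem 5.1(iii).* Let $f\ge0$ be Lipschitz with compact support, and let $h=1-e^{-f}$. The Laplace functionals of countably many such functions determine convergence in distribution. It is thus enough to prove that
$$\frac2L\int_0^{L/2}\exp\Big(-\sum_nf(k_n-u)\Big)\mathrm du\longrightarrow\exp\Big(-c_*\int h\Big)\qquad\text{a.s.}\tag{5.3}$$

Choose $\sigma\le1/10$ such that $\sigma(A_0+1)<1$. Write $k_n^v$ for the frequencies of a tree $v\in\mathcal V_L$. By Proposition 5.3 with $A=1$, the left-hand side of (5.3) differs by $o(1)$, almost surely, from
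$$W_L=\frac2L\int_0^{L/2}\prod_{v\in\mathcal V_L}\exp\Big(-\sum_nf(k_n^v-u)\Big)\mathrm du.$$

Let $\mathbb E'$ be the expectation given the masses and types in $\mathcal V_L$. Removing the tree $v$ changes $W_L$ by at most $CN_v(L)/L$. By the Efron–Stein inequality and (2.1), the conditional variance of $W_L$ is at most $CL^{3\sigma-1}$. Hence $W_L-\mathbb E'[W_L]\to0$ almost surely. By independence,
$$\mathbb E'[W_L]=\frac2L\int_0^{L/2}\prod_{v\in\mathcal V_L}\big(1-\pi_v(u)\big)\,\mathrm du,\qquad\text{where}\quad\pi_v(u)=\mathbb E'\Big[1-e^{-\sum_nf(k_n^v-u)}\Big].$$

We estimate $\pi_v$. By Proposition 3.1, outside an event of probability $C/(x_vL)$, the frequencies of $v$ in $[0,L]$ are separated by at least
$$x_v^{-1}(x_vL)^{-A_0}\ge L^{1-\sigma(A_0+1)}.$$
For large $L$, this exceeds the diameter of the support of $f$. At most one term $f(k_n^v-u)$ is then nonzero, so that
$$1-e^{-\sum_nf(k_n^v-u)}=\sum_nh(k_n^v-u).$$
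On the exceptional event, the difference between the two sides has integral at most $CN_v(L)$ over $u\in[0,L/2]$. By (2.3), this contributes $o(x_vL)$ to the expectation.

Now apply Lemma 5.4 to the tree $v$ rescaled to mass $1$, with cut-off $x_vL$ and $\varepsilon=x_v$. This is allowed, since $x_vL\ge L^{\sigma/2}$ and $x_v\ge(x_vL)^{-2/\sigma}$. After a change of variables we get, uniformly in $v\in\mathcal V_L$,
$$\int_0^{L/2}\Big|\pi_v(u)-c_*x_v\int h\,\Big|\,\mathrm du=o(x_vL).$$

The difference of two products of numbers in $[0,1]$ is at most the sum of the differences of their factors. Therefore
$$\mathbb E'[W_L]=\prod_{v\in\mathcal V_L}\Big(1-c_*x_v\int h\Big)+o(1).$$
The largest $x_v$ tends to $0$, and $\sum_vx_v\to1$ almost surely by (5.1). The product thus tends to $\exp(-c_*\int h)$, which proves (5.3). ∎

*Proof of Theorem 5.1(iv).* Point (iii) gives the limiting probability that $(U_L,U_L+s]$ contains no frequency. Since $k_{n+1}/k_n\to1$ by (i), this reads
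$$\frac1L\sum_{n:\,k_n\le L}(k_{n+1}-k_n-s)^+\longrightarrow e^{-c_*s}\qquad(s>0).$$
These functions of $s$ are convex and their limit is differentiable, so their right derivatives converge as well. Hence the proportion of $m\le n$ such that $k_{m+1}-k_m>s$ tends to $e^{-c_*s}$. We conclude by noting that, by (i),
$$m(\lambda_{m+1}/\lambda_m-1)\sim(1+a)\,c_*(k_{m+1}-k_m).\qquad∎$$

**Remark 5.5.** Weyl's law and points (iii) and (iv) also hold for the Laplacian with no condition at the root. By (a), removing the condition changes $N$ by at most $1$. The first part of Lemma 5.2 keeps its proof on the space $H(\mathcal T)\oplus\mathbb R$, with the scalar product $\mathcal E(f,g)+\mu(fg)$. Indeed, if $\psi$ is a mode with eigenvalue $\lambda$ of a side tree rooted at $v$, its residual there is $f\mapsto\frac{\lambda}{1+\lambda}f(v)\mu(\psi)$. The new frequencies can therefore be matched with those of the same trees $\mathcal V_L$.

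## Appendix. Proof of Example 1.1

Let $\varpi_i(\mathrm ds)=\sum_n\nu_i(s_n\in\mathrm ds)$, a measure on $(0,1)$. At most one fragment is larger than $1/2$, and $\nu_i(s_1\le1/2)<\infty$. Thus (H1) is equivalent to $\int_{(0,1/2]}s^p\,\varpi_i(\mathrm ds)<\infty$, and (H2) says that $\varpi_i((1/2,1-r))$ is of order $r^{-\gamma}$.

The stable tree with parameter $\beta\in(1,2]$ has $a=1-1/\beta$, and $\beta=2$ is the Brownian case. The Lévy measure of its tagged fragment is proportional to $e^x(e^x-1)^{-1-a}\,\mathrm dx$, see [6, 18]. This measure is the image of $s\,\varpi(\mathrm ds)$ by $-\log$, see [7, Chapter 3]. Hence $\varpi(\mathrm ds)$ is proportional to $s^{a-2}(1-s)^{-1-a}\,\mathrm ds$. We can take $\gamma=a$ and any $p\in(1-a,1)$.

The limits of the beta-splitting and alpha models are binary fragmentation trees, indexed by $a\in(0,1)$, see [13] and also [21]. For these, $\varpi$ has a density proportional respectively to
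$$(s(1-s))^{-1-a}\qquad\text{and}\qquad a(s(1-s))^{-1-a}+(2-4a)(s(1-s))^{-a}.$$
We can take $\gamma=a$ and any $p\in(a,1)$. ∎

The hypotheses (H1) and (H2) do not involve the types of the children. Multi-type examples are therefore obtained by giving each type one of these measures, with a common $a$. Types can then be assigned to the children by any irreducible rule under which the largest fragment changes type at a finite rate.
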